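\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\spe}{sp}
\def\from{\colon}
\def\Z{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\A{\mathbf{A}}
\def\Gm{\mathbf{G}_m}
\def\DD{\mathbb{D}}
\def\OO{\mathcal{O}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\LL{\mathcal{L}}
\def\M{\mathcal{M}}
\def\cS{\mathcal{S}}
\newcommand{\ol}{\overline}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\newcommand{\ls}[1]{(\!(#1)\!)}

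\numberwithin{equation}{subsection}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[Theorem]{Definition}

\title{Special affinoids for every supercuspidal representation of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a nonarchimedean local field. Weinstein predicted that the whole supercuspidal spectrum of $\GL_n(K)$ is accounted for by special affinoids in the Lubin-Tate perfectoid space. We prove this for every $K$ and every $n$, with no tameness hypothesis. We construct a family of pairwise disjoint affinoids whose reductions are perfections of smooth affine varieties, and we show that the Whittaker part of the cohomology of the Lubin-Tate space is the direct sum of the Whittaker parts of the cohomology of these varieties, even integrally. The construction uses neither types nor CM points. It rests on the fact that the Lubin-Tate space, taken modulo a maximal unipotent subgroup, is a quotient of a product of punctured one-dimensional formal vector spaces. When $K$ has characteristic $p$, we show that the Whittaker part is built from the curves $y^p-y=z^N$ and $y^p-y=zR(z)+cz$, with $R$ additive.
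\end{abstract}

\section{Introduction}

Let $K$ be a nonarchimedean local field of residue characteristic $p$, let $n\geq 2$, and let $D/K$ be the division algebra of invariant $1/n$. The group $\GL_n(K)\times D^\times\times W_K$ acts on the cohomology of the Lubin-Tate tower of height $n$, and this action realizes the local Langlands and Jacquet-Langlands correspondences (\cite{Boy}, \cite{HT}). In \cite{W1} Weinstein showed, for $K$ of positive characteristic, that at infinite level the tower is cut out of a product of formal vector spaces by a single determinant equation. Inside the resulting perfectoid space he found affinoids whose reductions are perfections of smooth affine varieties, and whose cohomology is responsible for one class of supercuspidal representations. He predicted that such special affinoids exist in sufficient number to account for all supercuspidals.

In this paper we prove the prediction, for all $K$, $n$ and $p$. Let $\M^\circ$ be a geometric connected component of the Lubin-Tate perfectoid space. Let $U\subset\GL_n(K)$ be a maximal unipotent subgroup, with a generic character $\psi$. We attach to $(U,\psi)$ a $U$-stable family of pairwise disjoint open affinoids $Z\subset\M^\circ$. Our main result (Thm.~\ref{main}) says that each reduction $\ol Z$ is the perfection of a smooth affine variety of dimension $n-1$, and that specialization induces an isomorphism
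\[ \bigoplus_{Z \bmod U} H^{n-1}_c(\ol Z)^{\psi}\ \xrightarrow{\ \sim\ }\ H^{n-1}_c(\M^\circ)_{U,\psi}. \]
The coefficients may be $\Ql$, $\ol\Z_\ell$ or $\ol\FF_\ell$, and the proof is purely local. Since supercuspidal representations are generic, it follows (Thm.~\ref{cusp}) that translates of the classes coming from the $\ol Z$ span the entire supercuspidal part of the cohomology. In particular, for every supercuspidal $\pi$ there is a $Z$ for which the natural map
\[ H^{n-1}_c(\ol Z,\Ql)\to \pi\boxtimes\JL(\pi)^\vee\boxtimes\rec(\pi)^\vee\left(\tfrac{1-n}{2}\right) \]
is nonzero.

The idea is easiest to see when $n=2$. Then $\M^\circ$ is the space of pairs $(x_1,x_2)$ in a formal vector space of height 2 with prescribed determinant. Forgetting $x_1$ makes it a torsor under $U=K$ over a punctured perfectoid disc, and $\psi$ turns this torsor into a rank one sheaf $\LL$. Points where $\LL$ is wildly ramified contribute nothing to cohomology. As a result the cohomology of $\LL$ is carried by one circle and a collection of small closed discs, on each of which $\LL$ has good reduction. Their preimages are unions of special affinoids.

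For general $n$ we show that $\M^\circ/U$ is the quotient by a compact group of a product $Y_2\times\dots\times Y_n$, where $Y_m$ is the punctured one-dimensional formal vector space of height $m(m-1)$. The sheaf attached to $\psi$ is a tensor product of sheaves which each involve only two adjacent factors, so the one-variable argument can be applied $n-1$ times. Ordinarily this would fail, because reductions of curves degenerate in families. Here, however, the parameter space $Y_m$ is the adic spectrum of a {\em field}, with residue field $\ol\FF_q$. After a finite extension of that field each family of circles or discs has constant reduction. Thus $\ol Z$ is obtained from a product of copies of $\A^1$ and $\Gm$ by taking an \'etale cover and then a free quotient. In \S\ref{explicit} we determine the shape of the resulting Artin-Schreier equations when $K$ has characteristic $p$.

Special affinoids have previously been constructed one family at a time, by expanding equations around a CM point. The depth zero case goes back to Yoshida \cite{Yos}. Parameters induced from sufficiently regular characters were treated by Boyarchenko and Weinstein \cite{BW} for the unramified extension, by Tokimoto \cite{Tok} for totally tamely ramified extensions, and by Onishi \cite{Oni} for partially ramified tame extensions. Takaya \cite{Tak} extends the unramified case to other local Shimura varieties. All supercuspidals are covered when $n=2$ and $p$ is odd \cite{W2}. Beyond the essentially tame representations, the only case we know of is that of simple supercuspidals and their twists, due to Imai and Tsushima \cite{IT}. The specialization map was introduced into the subject by Mieda \cite{Mie}. These works give information which we do not. We do not compute the position of $Z$ or its stabilizer in $\GL_n(K)$, so we obtain no statement about types, and we do not show that our affinoids agree with theirs where both are defined.

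Several of our tools are borrowed. Integrating out the $Y_m$ in turn is the Drinfeld-Laumon chain of Fourier transforms \cite{Lau1}, which Ansch\"utz and Le Bras \cite{ALB} carried over to the Fargues-Fontaine curve. The spaces $Y_m$ appear in the two tower isomorphism of \cite{Bar}. The analogue of $\M^\circ/U$ for Deligne-Lusztig varieties is studied in \cite{Dud}. The one-variable argument is a form of stationary phase, in the spirit of \cite{Lau2} and \cite{AS}; for local systems on annuli in general see \cite{Ram}.

\subsection{Notation and basic definitions}

The field $K$ has uniformizer $\varpi$ and residue field $\FF_q$. We put $k=\ol\FF_q$, and $C$ is a completed algebraic closure of $K$. All analytic spaces are regarded as diamonds over $k$, and unadorned products are taken over $k$. In particular a perfectoid space over $C$ is identified with its tilt over $C^\flat$. We use the \'etale cohomology of \cite{Sch}, which agrees with that of \cite{Hub} on rigid spaces.

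Fix a prime $\ell\neq p$ and a nontrivial smooth character $\psi\from K\to\mu_{p^\infty}\subset\Ql$. The ring $\Lambda_0=\Z_\ell[\mu_{p^\infty}]$ is a discrete valuation ring with uniformizer $\ell$. Unless otherwise stated, coefficients are in its residue field $\FF$. If $M$ is a smooth representation of a pro-$p$ group with a character called $\psi$, then $M^\psi$ is the direct summand on which the group acts through $\psi$.

In \S\ref{reductions} and \S\ref{disc}, $L$ is the completed algebraic closure of a Laurent series field over $k$. For example, $L$ could be $C^\flat$.

\section{Reductions of affinoids}\label{reductions}

\subsection{Quotients and constant affinoids}

By an {\em affinoid} over $L$ we mean a perfectoid space $Z=\Spa(R,R^\circ)$. Its {\em reduction} is the perfect $k$-scheme $\ol Z=\Spec R^\circ/R^{\circ\circ}$, which is unchanged by tilting.

\begin{lemma}\label{quotient}
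If a map of affinoids $Z_1\to Z$ is a torsor under a profinite group $\Gamma$, then $\ol Z=\ol Z_1/\Gamma$.
\end{lemma}

\begin{proof}
Passing to a limit, we may assume that $\Gamma$ is finite. The map $\OO(\ol Z)\to\OO(\ol Z_1)^\Gamma$ is injective. If $f$ is a power-bounded function on $Z_1$ with invariant reduction $\ol f$, then $\prod_\gamma(T-\gamma f)$ reduces to $(T-\ol f)^{\#\Gamma}$. So $\ol f^{\,p^a}\in\OO(\ol Z)$ for some $a$, and this ring is perfect.
\end{proof}

Let $X=\Spec R_0$ be the perfection of a smooth connected affine $k$-variety. For a perfectoid field $E\supset k$, the {\em constant affinoid} $X_E$ is the one with ring of functions $R_0\hat\otimes_kE$. Its spectral norm is a valuation, the {\em Gauss point}. A local system $\LL$ on $X_E$ has {\em good reduction} if it is the pullback of a local system $\ol\LL$ on $X$.

\subsection{The specialization map}\label{specialization}

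Suppose $\ol Z$ is the perfection of a scheme of finite type. Choose $f_1,\dots,f_r\in R^\circ$ whose reductions generate $\OO(\ol Z)$ as a perfect $k$-algebra, put $f_0=1$, and let $j\from\ol Z\to Y$ be the resulting projective closure. The canonical compactification $Z^c$ of $Z$ over $L$ is covered by the rational subsets on which one of the $\abs{f_i}$ is largest. On the $i$th subset the functions $f_{i'}/f_i$ map the coordinate ring of the $i$th chart of $Y$ into $\OO^+$ modulo topologically nilpotent elements. Lifting \'etale algebras gives a morphism of \'etale sites $\lambda\from Z^c\to Y$ with $\lambda^{-1}(\ol Z)=Z$. For a torsion sheaf $\G$ on $\ol Z$ we obtain
\[ \spe\from R\Gamma_c(\ol Z,\G)=R\Gamma(Y,j_!\G)\to R\Gamma(Z^c,\lambda^*j_!\G)=R\Gamma_c(Z,\lambda^*\G). \]
This is independent of $Y$, as any two choices are dominated by a third. It is compatible with automorphisms, including those which move $L$, and with pullback along the torsors of Lemma~\ref{quotient} when both reductions are perfectly of finite type.

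If $Z$ is constant and $\G$ is a local system, then $\spe$ is an isomorphism. Indeed $R\Gamma_c(Z,\lambda^*\G)$ is the compactly supported cohomology of the nearby cycles (\cite{Hub}, \S3.5 and \S5.7), and on a smooth formal scheme the nearby cycles of $\lambda^*\G$ are just $\G$.

\subsection{Pro-$p$ covers}

\begin{prop}\label{prop-p}
Let $Q\to X_L$ be a connected torsor under a pro-$p$ group $\Gamma$, and let $I\subset\Gamma$ be the subgroup acting trivially on $\ol Q$. Then $\ol Q\to X$ is a connected pro-\'etale torsor under $\Gamma/I$.
\end{prop}

\begin{proof}
We may assume that $\Gamma$ is finite. By Lemma~\ref{quotient} it is enough to show that $\ol Q\to X$ is finite \'etale, which we do by induction on $\#\Gamma$. Let $v'$ be a point of $Q$ over the Gauss point $v$. If the inertia group of $v'$ is $\Gamma$, then $v'$ is the only point over $v$, and so it computes the spectral norm of $Q$. Then $\Gamma$ acts trivially on $\ol Q$, and $\ol Q=X$.

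Otherwise the inertia group lies in a normal subgroup of index $p$. This defines a cover $y^p-y=f$ of $X_L$ which is unramified at $v$. Thus $\abs{f-g^p+g}\leq 1$ for some $g$ in the completed residue field of $v$. Altering $f$ by a function of norm $<1$ does not alter the cover. So by approximation we may assume that $f=\sum_{i\geq0}f_i\tau^{-i}$ and $g=\sum_{i>0}g_i\tau^{-i}$ are finite sums, with $f_i\in R_0$, $g_i\in\Frac R_0$, and $\tau\in L$ a pseudo-uniformizer. Comparing coefficients gives $g_i=g_{i/p}^p-f_i$, where $g_{i/p}=0$ if $p\nmid i$. By induction on $i$, every $g_i$ lies in $R_0$. The cover is therefore $y^p-y=f_0$, which is the constant affinoid $X'_L$ attached to a connected \'etale cover $X'\to X$. Now apply the inductive hypothesis to $Q\to X'_L$.
\end{proof}

\section{Rank one sheaves on a punctured disc}\label{disc}

In this section $\LL$ is a rank one local system with monodromy in $\mu_{p^\infty}$. We say that $\LL$ is {\em split} or {\em unramified} at a rank one point if the corresponding character of the Galois group of the completed residue field is trivial or unramified, respectively. A perfectoid disc or annulus has the same points and \'etale site as the rigid one, and we pass freely between them.

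\subsection{Discs and annuli}

\begin{lemma}\label{theta}
Let $A$ be a closed annulus (resp., a closed disc) over $L$ with coordinate $u$, and let $\eta_r\in A$ be the Gauss norm of radius $r$. Given $\LL$ on $A$, there is a function $\theta(r)$, the maximum of finitely many functions $\abs{a}r^i$ with $a\in L$ and $i\neq0$ (resp., $i>0$), with the following properties.
\begin{enumerate}
\item $\LL$ is trivial on the set where all these $\abs{au^i}$ are $<1$. In particular it is split at $\eta_r$ if $\theta(r)<1$.
\item If $\theta(r)=1$, then $r\in\abs{L^\times}$, and $\LL$ has good and nontrivial reduction on the circle $\abs u=r$ (resp., the disc $\abs u\leq r$).
\item If $\theta(r)>1$, then $\LL$ is ramified at $\eta_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the usual normal form for Witt vectors (cf.~\cite{Pul}). The sheaf comes from a class in $W_e(\OO(A))/(F-1)$ for some $e$. Witt vectors with topologically nilpotent entries lie in the image of $F-1$. So the class has a representative with entries in $L[u^{\pm1/p^\infty}]$ (resp., $L[u^{1/p^\infty}]$), and this is a finite sum of terms $p^j[au^\alpha]$. Modulo $F-1$ we can remove the terms with $\alpha=0$ and multiply the other exponents by powers of $p$. The class becomes
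\[ \sum_{j<e}\ \sum_{p\nmid i}p^j[a_{ij}u^i], \]
and we put $\theta(r)=\max\abs{a_{ij}}r^i$. Part (1) is Hensel's lemma.

In part (2) the entries are power-bounded, so the reduction is good. Let $j$ be least such that some $\abs{a_{ij}}r^i=1$. Modulo $p^{j+1}$ the reduction is the Artin-Schreier class of a function with a pole of order prime to $p$, so it is nontrivial.

For part (3), let $j$ be least such that some $\abs{a_{ij}}r^i>1$. Discard the terms with smaller $j$, which are unramified at $\eta_r$, and reduce modulo $p^{j+1}$. We are left with the Artin-Schreier class of $f=\sum_ia_{ij}u^i$, and $\abs f>1$ at $\eta_r$. If this were unramified we would have $\abs{f-g^p}<\abs f$ for some $g$ in the completed residue field of the rigid space at $\eta_r$. But the derivation $u\,d/du$ has norm $\leq1$, kills $g^p$, and preserves the norm of $f$.
\end{proof}

\subsection{Critical affinoids}

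Let $\DD=\Spa L\times\Spa k\ls{u^{1/p^\infty}}$ be the punctured open unit disc. Consider the following condition on a sheaf $\LL$ on $\DD$:
\begin{equation}\label{star}
\text{$\LL$ is nontrivial, and it is split at $\eta_r$ for a sequence of radii $r\to1$.}
\end{equation}
The function $\log\theta$ is convex in $\log r$. So \eqref{star} implies that there is an $r_0\in(0,1)$ such that case (1), (2) or (3) of Lemma~\ref{theta} holds according as $r>r_0$, $r=r_0$ or $r<r_0$.

\begin{defn}
Assume \eqref{star}. The {\em critical circle} is $\{\abs u=r_0\}$. A {\em critical disc} is a closed disc $\{\abs{u-a}\leq\abs b\}\subset\DD$, with $0<\abs b<\abs a$, on which $\LL$ has good reduction and $H^1_c(\A^1,\ol\LL)\neq0$. These are the {\em critical affinoids} of $\LL$.
\end{defn}

On a critical affinoid $\ol\LL$ is a nontrivial rank one sheaf on an affine curve. Its compactly supported cohomology therefore lies in degree 1.

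\begin{prop}\label{stationary}
Assume \eqref{star}. The critical affinoids are pairwise disjoint. If $S$ is their union, and $A\subset\DD$ is a closed annulus containing the critical circle in its interior, then $R\Gamma_c(A\setminus S,\LL)=0$.
\end{prop}

\begin{proof}
Call a closed disc in $\DD$ {\em maximal} if $\LL$ has good and nontrivial reduction on it. Critical discs are maximal. There are no maximal discs in the region $\abs u\geq r_0$, since $\LL$ is trivial on every closed disc there. Let $0<\abs a<r_0$, and apply Lemma~\ref{theta} to the discs around $a$. One possibility is that $a$ lies in a unique maximal disc, and $\LL$ is ramified at the Gauss norm of every larger disc in $\DD$. The other is that $\LL$ is trivial on the open disc of radius $\abs a$ around $a$, in which case we call that open disc {\em exceptional}. This proves disjointness.

Let $B\subset A$ be the disjoint union of the open subsets $A\cap\{\abs u\geq r_0\}$, the maximal discs in $A$, and the exceptional discs in $A$. Then $B$ contains every rank one point of $A$ at which $\LL$ is unramified. We have just seen this for Gauss norms. Any other rank one point has residue field $k$, so that if $\LL$ is unramified there it is split, and hence trivial on a closed disc containing the point.

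Let $\G$ be the extension by zero to $\DD$ of $\LL|_{A\setminus B}$, and let $\nu$ be the projection from the \'etale site of $\DD$ to its topological space. We claim that $R\nu_*\G=0$. Let $x$ be a point, with rank one generization $x_0$. The stalk at $x$ is the cohomology of $\G$ on the localization $\{x,x_0\}$. It is built from the Galois cohomology of $\LL$ over the henselized residue fields of $x$ and $x_0$ (\cite{Hub}, Prop.~2.3.10). There are two cases in which $\G$ is nonzero on this localization.
\begin{itemize}
\item Suppose $x_0\in A\setminus B$. The wild inertia group of $x_0$ is a normal pro-$p$ subgroup of both Galois groups, and it acts through a nontrivial character. So both cohomologies vanish.
\item Suppose $x_0\in B$ and $x\in A\setminus B$, so that only the cohomology at $x$ appears. Then $x$ is the point at infinity of a maximal disc, or the inner boundary point of the critical circle. In either case $\ol\LL$ is a nontrivial local system on the complement of the corresponding point in $\mathbf{P}^1$. (On the critical circle only negative powers of $u$ survive in the reduction, because $\theta(r)<1$ for $r>r_0$.) So $\ol\LL$ is wildly ramified at that point, and the cohomology at $x$ vanishes.
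\end{itemize}
Thus $R\Gamma_c(A\setminus B,\LL)=R\Gamma(\DD,\G)=0$, and $R\Gamma_c(A,\LL)$ is the direct sum of the cohomologies of the pieces of $B$.

An exceptional disc would contribute to $H^2_c(A,\LL)$, which is dual to $H^0(A,\LL^{-1})=0$. So there are none in $A$. A maximal disc which is not critical contributes nothing, by \S\ref{specialization}. Finally, let $r_1$ be the outer radius of $A$. The sheaf $\LL$ is trivial on the set $\{r_0<\abs u\leq r_1\}$, by Lemma~\ref{theta}(1). This set is the complement of one closed disc in another, so its compactly supported cohomology vanishes. Therefore $R\Gamma_c(A\cap S,\LL)\to R\Gamma_c(A,\LL)$ is an isomorphism.
\end{proof}

\begin{lemma}\label{persist}
Assume \eqref{star}, and let $h\from\DD\to\DD$ be given by a nonzero series in $uk\ps u$. Then $h^*\LL$ satisfies \eqref{star}, and the preimage of a critical affinoid of $\LL$ is a union of critical affinoids of $h^*\LL$.
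\end{lemma}

\begin{proof}
The preimage of the critical circle is a circle, and the map on reductions is $z\mapsto cz^e$. This is tame up to a power of Frobenius, so $\ol\LL$ stays nontrivial. Outside this circle $h^*\LL$ is split. This gives \eqref{star} and identifies the critical circle.

By Weierstrass preparation the preimage of a critical disc is a finite union of closed discs. Each of them induces a finite surjection $\A^1\to\A^1$ on reductions. With $\Ql$-coefficients, pullback along such a map is injective on $H^1_c$. The dimension of $H^1_c$ is the same over $\FF$ as over $\Ql$, by the Grothendieck-Ogg-Shafarevich formula.
\end{proof}

\section{A chain of formal vector spaces}

\subsection{The Lubin-Tate perfectoid space}\label{LT}

Let $\E_m=\OO(1/m)$ be the stable bundle of rank $m$ and degree 1 on the Fargues-Fontaine curve of $K$, and let $D_m$ be its endomorphism algebra, so that $D=D_n$. We use the classification of vector bundles, pointwise and in families, from \cite{FF} and \cite{FS}, Ch.~II. The sheaf of sections of $\E_m$ is the formal vector space of dimension 1 and height $m$, that is, the universal cover of the one-dimensional formal $\OO_K$-module of height $m$ over $k$. Its sheaf of nonzero sections is
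\[ V_m=\Spa k\ls{u^{1/p^\infty}}. \]
The group $\OO_{D_m}^\times$ acts through automorphisms of $k\ps u$, and together with $u\mapsto u^q$ it generates $D_m^\times$.

Fix isomorphisms $\det\E_m\cong\E_1$. Let $\M$ be the space of $n$-tuples $(x_1,\dots,x_n)$ of sections of $\E_n$ for which $x_n\wedge\dots\wedge x_1$ lies in $V_1$. Let $t\in V_1(C^\flat)$ be a generator of the Tate module of the Lubin-Tate group of height 1. The fiber $\M^\circ$ of $\M\to V_1$ over $t$ is a geometric connected component of the Lubin-Tate space at infinite level (\cite{W1}, Thm.~4.5.1; \cite{W2}, \S2; \cite{SW}, \S6.4). It is an increasing union of affinoids. It is also an $\SL_1(D)$-torsor over Drinfeld's space $\Omega$, a smooth rigid space of dimension $n-1$ over $C$ (\cite{FGL}; \cite{SW}, \S7.2).

Let $G=\GL_n(K)\times D^\times\times W_K$. As in \cite{W1}, \S5.3, the determinant, the reduced norm and local class field theory define a surjection $G\to K^\times$, whose kernel $G^\circ$ acts on $\M^\circ$. Here $W_K$ acts through $k$-linear automorphisms of $C^\flat$. We write $(D^\times\times W_K)^\circ=G^\circ\cap(D^\times\times W_K)$.

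For a $\Lambda_0$-algebra $\Lambda$ and a quasi-compact open $V\subset\M^\circ$, put
\[ R\Gamma_c(V,\Lambda)=\varinjlim_{D'}R\Gamma_c(V/D',\Z_\ell)\otimes^{\mathbf L}\Lambda, \]
where $D'$ runs over small open pro-$p$ subgroups of $\SL_1(D)$. Each $V/D'$ is a smooth quasi-compact rigid space, so each term is a perfect complex (\cite{Hub}, Ch.~6). Then $H^i_c(\M^\circ,\Lambda)$ is the direct limit of the $H^i_c(V,\Lambda)$. One gets the same groups from the finite layers of the Lubin-Tate tower \cite{FGL}.

Let $U\subset\GL_n(K)$ be the group of substitutions $x_i\mapsto x_i+\sum_{j>i}g_{ij}x_j$, with the character $\psi(g)=\psi(g_{12}+\dots+g_{n-1,n})$. It is the increasing union of compact open subgroups, and its compact subgroups are pro-$p$.

\subsection{The quotient by $U$}

\begin{lemma}\label{bundles}
Let $m\geq2$. Over a geometric point, a nonzero map $\E_m\to\E_{m-1}$ is surjective, a nonzero section of $\E_m$ has cokernel isomorphic to $\E_{m-1}$, and a nonsplit extension of $\E_{m-1}$ by $\OO$ is isomorphic to $\E_m$.
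\end{lemma}

\begin{proof}
The image of a nonzero map has degree $\geq1$ and slope $\leq1/(m-1)$, so it is all of $\E_{m-1}$. A nonzero section is saturated, since $\E_m$ contains no line bundle of positive degree. Its cokernel has degree 1 and positive slopes, so it is $\E_{m-1}$. An extension has degree 1 and nonnegative slopes. If it is not $\E_m$ then it surjects onto $\OO$, and this splits it because $\Hom(\E_{m-1},\OO)=0$.
\end{proof}

Let $Y_1=V_1$, and for $m\geq2$ let $Y_m$ be the space of nonzero maps $f_m\from\E_m\to\E_{m-1}$. The bundle $\E_m^\vee\otimes\E_{m-1}$ is semistable of rank $m(m-1)$ and degree 1. Therefore $Y_m\cong V_{m(m-1)}$. In particular
\[ Y_m=\Spa F_m,\qquad F_m\cong k\ls{u^{1/p^\infty}}. \]
By the lemma, $f_m$ fits into a unique exact sequence
\[ 0\to\OO\xrightarrow{s_m}\E_m\xrightarrow{f_m}\E_{m-1}\to0 \]
which is compatible with the chosen identifications of determinants. The map $s_m\from Y_m\to V_m$ is an $\SL_1(D_{m-1})$-torsor, and the extension class makes $Y_m$ an $\SL_1(D_m)$-torsor over the space of nonzero elements of $\Ext^1(\E_{m-1},\OO)$. We write $s_1$ for the identity of $Y_1$.

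Put
\[ P=\Spa C^\flat\times Y_2\times\dots\times Y_n, \]
which maps to $Y_1$ via $t$. Let $Q\to P$ be the space of tuples $(x_1,\dots,x_n)$ of sections of $\E_n$ such that $f_{m+1}\circ\dots\circ f_n(x_m)=s_m$ for all $m$. The group $J=\prod_{m=2}^n\SL_1(D_m)$ acts on $P$ and $Q$ by
\begin{equation}\label{action}
f_m\mapsto d_{m-1}f_md_m^{-1},\qquad s_m\mapsto d_ms_m,\qquad x_i\mapsto d_nx_i,
\end{equation}
where $d_1=1$. This commutes with $U$. The action on $P$ is faithful: if $d_{m-1}=1$ and $f_m(d_m^{-1}-1)=0$, then $d_m=1$. Write $J=H\times\SL_1(D)$.

\begin{prop}\label{chain}
The map $Q\to P$ is a $U$-torsor, and $(x_1,\dots,x_n)$ defines an $H$-torsor $Q\to\M^\circ$. Thus $\M^\circ/U=P/H$.
\end{prop}

\begin{proof}
The lifts of a section through $f_m$ form a torsor under $H^0(\OO)=K$, which gives the first claim. The normalization of the $s_m$ shows that $x_n\wedge\dots\wedge x_1=t$. Conversely, given a point of $\M^\circ$, Lemma~\ref{bundles} shows by descending induction that $\E_n/\langle x_{m+1},\dots,x_n\rangle$ is a vector bundle which is pointwise isomorphic to $\E_m$. A lift to $Q$ is a choice, for each $m<n$, of an isomorphism of this bundle with $\E_m$ which respects determinants.
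\end{proof}

\begin{lemma}\label{compact}
Let $\tilde V\to V$ be a $U$-torsor over a quasi-compact separated perfectoid space, equivariant for a profinite group commuting with $U$. Then there are a compact open $U_0\subset U$ and an open $\tilde V_0\subset\tilde V$, stable under the profinite group, such that $\tilde V_0\to V$ is a $U_0$-torsor.
\end{lemma}

\begin{proof}
Choose a stable quasi-compact open $\tilde V_1$ which surjects onto $V$. Since $\tilde V_1\times_V\tilde V_1$ is quasi-compact, the $g\in U$ for which $g\tilde V_1$ meets $\tilde V_1$ lie in a compact open subgroup $U_0$. Take $\tilde V_0=U_0\tilde V_1$.
\end{proof}

\subsection{The sheaves $\LL_m$}\label{sheaves}

For $1\leq m<n$, the lifts of $s_m$ through $f_{m+1}$ form a $K$-torsor $T_m$ over $Y_m\times Y_{m+1}$. Let $\LL_m$ be the rank one sheaf attached to $T_m$ by $\psi$. The pushout of $Q$ along $g\mapsto g_{m,m+1}$ is the pullback of $T_m$. So the sheaf on $P$ attached to $Q$ by $\psi$ is
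\[ \LL=\LL_1\otimes\dots\otimes\LL_{n-1}. \]

Let $L=L_m$ be a completed algebraic closure of $F_m$; for $m=1$ we take $C^\flat$. We identify sections of $\E_m$ over $L$ with elements of the maximal ideal of $\OO_L$. Then $L$ is also a completed algebraic closure of $k\ls s$, where $s=s_m$. Any section $\sigma$ defines, in the same way as $s$, a sheaf $\LL_\sigma$ on the punctured disc $\DD=\Spa L\times Y_{m+1}$, and $\LL_s$ is the pullback of $\LL_m$. We have $\LL_{\sigma+\sigma'}=\LL_\sigma\otimes\LL_{\sigma'}$. If $\sigma\neq0$, there is a continuous $k$-linear endomorphism $\iota$ of the field $L$ with $\iota(s)=\sigma$, and then $\LL_\sigma$ is the base change of $\LL_s$ along $\iota$.

\begin{prop}\label{starholds}
The sheaf $\LL_s$ satisfies \eqref{star}.
\end{prop}

\begin{proof}
On the circle $\abs u=\abs s$ the torsor $T_m/\OO_K$ has finite monodromy. So $\LL_{\varpi^js}$ is trivial there for large $j$. The section $\varpi^js$ has absolute value $\abs s^{q^{mj}}$, and it is the image of $s$ under an automorphism of $L$. Therefore $\LL_s$ is trivial on the circle $\abs u=\abs s^{q^{-mj}}$ for large $j$.

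Suppose $\LL_s$ is trivial on $\DD$. By base change so is $\LL_{as}$ for every $a\in K$. These are the sheaves attached to $T_m$ by all the smooth characters of $K$, so $T_m/\OO_K$ has a section over $\DD$. Now $T_m$ is pulled back from a $K$-torsor $T$ over the space $\mathcal B$ of nonzero elements of $\Ext^1(\E_m,\OO)$ over $L$. Since $\DD\to\mathcal B$ is a torsor under a profinite group, the image of our section is an open and closed subset of $T/\OO_K$ with finite nonempty fibers over $\mathcal B$. So $T$ is disconnected.

On the other hand, extend $s$ to an injection $\OO^m\to\E_m$. Its cokernel has length one, and is supported at a point with residue field an untilt $L^\sharp$. Applying $\Hom(-,\OO)$ gives an exact sequence
\[ 0\to K^m\to\A^1_{L^\sharp}\to\Ext^1(\E_m,\OO)\to0, \]
whose middle term classifies extensions together with lifts of the $m$ sections. Thus the connected space $\A^1_{L^\sharp}\setminus K^m$ surjects onto $T$, a contradiction.
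\end{proof}

\subsection{The critical locus}\label{locus}

A finite extension $E/F_{m+1}$ is the completed perfection of a finite separable extension of $k\ls u$. Using a uniformizer of the latter as coordinate, $\DD_E=\Spa L\times\Spa E$ is again a punctured disc. By Prop.~\ref{starholds} and Lemma~\ref{persist} we may speak of the critical affinoids of $\LL_s$ in $\DD_E$. These are unaffected by a change of uniformizer, or by raising it to a $p$th power.

\begin{defn}
The open subset $S_m\subset Y_m\times Y_{m+1}$ is the union, over all finite $E/F_{m+1}$, of the images of the critical affinoids of $\DD_E$.
\end{defn}

\begin{lemma}\label{clopen}
Each critical affinoid of $\DD_E$ is open and closed in the preimage of $S_m$.
\end{lemma}

\begin{proof}
If $E'/F_{m+1}$ is Galois, the critical affinoids of $\DD_{E'}$ are permuted by $\Gal(E'/F_{m+1})$ and by the absolute Galois group of $F_m$. So by Lemma~\ref{persist} the preimage of $S_m$ in $\DD_E$ is the union of their images, for $E'\supset E$ Galois. By the same lemma and disjointness, each of these images is either contained in the given critical affinoid or disjoint from it.
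\end{proof}

Let $A_m\subset Y_m\times Y_{m+1}$ be the open subset $\abs u^N\leq\abs{u'}\leq\abs u^{1/N}$, where $u$ and $u'$ are the coordinates on the two factors. Its preimage in $\DD_E$ is a closed annulus. We always take $N$ so large that this contains the critical circle in its interior, a condition which does not depend on $E$.

\begin{prop}\label{onestep}
For every bounded complex $\F$ of \'etale sheaves on $Y_{m+1}$ we have
\[ R\pr_{1!}\left((\LL_m\otimes\pr_2^*\F)|_{A_m\setminus S_m}\right)=0. \]
\end{prop}

\begin{proof}
We may check this after base change to $L$. Since $R\pr_{1!}$ commutes with filtered colimits, we may assume that $\F$ is a finite-dimensional representation of a finite Galois group over $F_{m+1}$. Let $E/F_{m+1}$ be a finite Galois extension which trivializes $\F$. Let $S(E)\subset\DD$ be the image of the union of the critical affinoids of $\DD_E$; that union is the full preimage of $S(E)$. By Prop.~\ref{stationary} and the Hochschild-Serre spectral sequence, $R\Gamma_c(A_{m,L}\setminus S(E),\LL_s\otimes\F)=0$. The $S(E)$ increase with $E$ and exhaust $S_{m,L}$, so the result follows on taking the direct limit.
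\end{proof}

\section{The special affinoids}

\subsection{The main theorem}

Let $S\subset P$ be the intersection of the preimages of $S_1,\dots,S_{n-1}$. The action \eqref{action} respects the product decomposition of $P$ and the torsors $T_m$, so it preserves $S$. The preimage of $S$ in $Q$ is therefore the preimage of a $U$-stable open subset $\cS\subset\M^\circ$.

The subset $\cS$ is also stable under $(D^\times\times W_K)^\circ$. Indeed, the same construction with $Y_1$ in place of $\Spa C^\flat$ defines an open subset of $\M$ whose fiber over $t$ is $\cS$. That subset is stable under $D^\times$, because \eqref{action} makes sense for all tuples $(d_1,\dots,d_n)\in\prod D_m^\times$ whose entries have equal reduced norms.

\begin{defn}
The {\em special affinoids} attached to $(U,\psi)$ are the connected components of $\cS$.
\end{defn}

\begin{Theorem}\label{main}
\begin{enumerate}
\item Each special affinoid $Z$ is an open affinoid in $\M^\circ$. Its reduction is the perfection of a smooth connected affine variety of dimension $n-1$. This variety is the quotient, by a free action of a finite group, of a Galois \'etale cover of $p$-power degree of some $\A^a\times\Gm^{n-1-a}$.
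\item For every $\Lambda_0$-algebra $\Lambda$ and every $i$, the specialization maps induce a $(D^\times\times W_K)^\circ$-equivariant isomorphism
\[ \bigoplus_{Z\bmod U}H^i_c(\ol Z,\Lambda)^\psi\to H^i_c(\M^\circ,\Lambda)_{U,\psi}. \]
Both sides vanish unless $i=n-1$.
\end{enumerate}
\end{Theorem}

On the left, the $\psi$-part is taken with respect to the stabilizer of $Z$ in $U$, which is compact. Equivalently, the left side is the module of $(U,\psi)$-coinvariants of the sum over all $Z$.

The proof has four steps:
\begin{enumerate}
\item After finite extensions of the $F_m$, each component of $S$ is covered by a constant affinoid on which $\LL$ has good reduction.
\item The passage from this constant affinoid to $Z$, up a $U$-torsor and down an $H$-torsor, is finite \'etale on reductions.
\item Specialization is an isomorphism on the $\psi$-part of the cohomology of $Z$.
\item The complement of $\cS$ has no $\psi$-part in its cohomology.
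\end{enumerate}

\subsection{A constant cover}\label{constant}

Fix a geometric point of $S$, and lift it to $\prod_m\Spa L_m$. We choose finite Galois extensions $E_m/F_m$ in the order $m=n,n-1,\dots,2$, and we put $E_1=C^\flat$. We always take $E_m$ such that every element of $J$ extends to an automorphism of it. By Krasner's lemma this can be arranged by a finite enlargement.

By Lemma~\ref{persist}, for all large $E_m$ our point lies in a critical affinoid of $\Spa L_{m-1}\times\Spa E_m$. Choose such an $E_m$, with coordinate $u_m$. The critical affinoid is given by
\begin{equation}\label{conditions}
\abs{u_m-a_m}\leq\abs{b_m}\qquad\text{or}\qquad\abs{u_m}=\abs{b_m},
\end{equation}
where we may take $a_m$ and $b_m$ to be algebraic over $F_{m-1}$, and we put $a_m=0$ in the second case. Its reduction $X_m$ is the perfection of $\A^1$ or $\Gm$, with coordinate $z_m=(u_m-a_m)/b_m$. When we come to choose $E_{m-1}$, we take it so large that it contains $a_m$ and $b_m$, and that the isomorphism of $\LL_{m-1}$ with the pullback of its reduction $\ol\LL_{m-1}$ is defined over it.

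Let $P'=\prod_{m=1}^n\Spa E_m$, and let $Z'\subset P'$ be defined by the $n-1$ conditions \eqref{conditions}. The $m$th condition cuts out the constant affinoid $(X_m)_{E_{m-1}}$ in $\Spa E_{m-1}\times\Spa E_m$. Taking successive fiber products, we find that $z_2,\dots,z_n$ give an isomorphism
\[ Z'\cong X_{C^\flat},\qquad X=X_2\times\dots\times X_n. \]
On $Z'$ the sheaf $\LL$ has good reduction $\ol\LL=\ol\LL_1\boxtimes\dots\boxtimes\ol\LL_{n-1}$, and every $\abs{u_m}$ is constant. By Lemma~\ref{clopen}, $Z'$ is open and closed in the preimage of $S$.

Let $J'$ be the profinite group consisting of elements of $J$ together with extensions to $E_2,\dots,E_n$, and let $H'\subset J'$ be the preimage of $H$. Then $Q'=Q\times_PP'$ is a $U$-torsor over $P'$, an $H'$-torsor over $\M^\circ$, and a $J'$-torsor over $\Omega$.

\begin{lemma}\label{free}
An element $\gamma\in J'$ which preserves $Z'$ acts on $X$ by substitutions $z_m\mapsto\alpha_mz_m+\beta_m$, either trivially or without fixed points. The elements which act trivially form an open pro-$p$ subgroup of $J'$.
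\end{lemma}

\begin{proof}
We have $\gamma(u_m)=h(u_m)$ for a series $h=c_mT+\dots\in k\ps T$. Call $\gamma$ {\em wild} on $E_m$ if $\gamma(b)/b$ reduces to 1 for all $b\in E_m^\times$. This holds for $m=1$, and for $m\geq2$ it means $c_m=1$. On $Z'$ we have
\[ \gamma(z_m)=(c_m+\varepsilon)\frac{b_m}{\gamma(b_m)}z_m+\frac{h(a_m)-\gamma(a_m)}{\gamma(b_m)}, \]
with $\varepsilon$ topologically nilpotent. The last term lies in $E_{m-1}$. This gives the form of the action. It also shows that all $\gamma$ near 1 preserve $Z'$ and act trivially on $X$.

Suppose $\gamma$ is wild on $E_{m-1}$, so that $\alpha_m=c_m$. In the case of a circle $\beta_m=0$. In the case of a disc $\abs{h(a_m)-\gamma(a_m)}\leq\abs{b_m}<\abs{a_m}$, which forces $c_m=1$. In both cases, either $\gamma$ has no fixed point on $X_m$, or it is trivial on $X_m$ and wild on $E_m$. By induction, if $\gamma$ has a fixed point on $X$ then it is trivial on $X$ and wild on every $E_m$. A compact group of wild automorphisms of $k\ps{u_m}$ is pro-$p$, and $J'$ acts faithfully on $P'$. This gives the last claim.
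\end{proof}

\subsection{$Z$ is an affinoid with smooth reduction}

Let $Z''$ be a connected component of the preimage of $Z'$ in $Q'$. By Lemma~\ref{compact}, $Z''\to Z'$ is a torsor under a compact subgroup $U_1\subset U$, and so $Z''$ is an affinoid. By Prop.~\ref{prop-p}, $\ol{Z''}\to X$ is a connected torsor under a quotient $U_1/I$. We do not yet know that $Z''$ is open, or that $U_1/I$ is finite. Both facts come from playing the solvability of $U$ against the semisimplicity of $J$.

\begin{lemma}\label{commutator}
Some open subgroup $J_1\subset J'$ preserves $Z''$ and acts trivially on $\ol{Z''}$.
\end{lemma}

\begin{proof}
First we recall why an open subgroup of $\SL_1(D_m)$ has open commutator subgroup (cf.~\cite{Rie}). The commutator map of the algebraic group $\SL_m$ is smooth at $(g,h)$ if $g$ and $h$ have no common nonzero fixed vector in the dual $\mathfrak{pgl}_m$ of the Lie algebra. This holds when $g$ is regular diagonal and $h$ is a unipotent Jordan block. An open subgroup is Zariski dense, so it contains a pair at which the commutator map is smooth. By the implicit function theorem its commutators contain an open set.

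By Lemma~\ref{free} there is an open $J_0\subset J'$ which preserves $Z'$ and acts trivially on $X$. We may assume that it maps isomorphically onto a product of open subgroups of the $\SL_1(D_m)$. Let $\Sigma\subset U\times J_0$ be the subgroup of elements which preserve $Z''$ and act trivially on $\ol{Z''}$. We claim that $\Sigma$ surjects onto $J_0$. Given $\gamma\in J_0$, some $(g,\gamma)$ preserves $Z''$, since $U$ is transitive on the components over $Z'$. This element acts on $\ol{Z''}$ as a deck transformation over $X$, which becomes trivial once $g$ is modified by an element of $U_1$. Since $U$ is solvable, a high enough derived subgroup of $\Sigma$ lies in $\{1\}\times J_0$. It equals the corresponding derived subgroup of $J_0$, which is open.
\end{proof}

Since $J_1$ commutes with $U$, it preserves every component of the preimage of $Z'$ in $Q'$. These components are therefore the preimages of the components of an open subset of $Q'/J_1$. But $Q'/J_1$ is finite \'etale over $\Omega$, so it is a rigid space, and is locally connected. Thus $Z''$ is open.

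Let $v'\in Z''$ lie over the Gauss point of $Z'$, and let $v_1$ be its image in $Q'/J_1$. Write $k(v')$ and $k(v_1)$ for the residue fields of these valuations. The scheme $\ol{Z''}$ is integral, and its function field embeds in $k(v')$. The extension $k(v')/k(v_1)$ is normal, and the stabilizer of $v'$ in $J_1$ surjects onto its automorphism group. By Lemma~\ref{commutator} the function field of $\ol{Z''}$ therefore lies in the perfection of $k(v_1)$. In particular $k(v_1)$ has transcendence degree $n-1$ over $k$, which is the dimension of $Q'/J_1$. In this case Abhyankar's theorem says that $k(v_1)$ is finitely generated. It follows that $\ol{Z''}\to X$ is finite.

Let $Z$ be the image of $Z''$ in $\M^\circ$, and let $\Gamma$ be the stabilizer of $Z''$ in $H'$. The space $Z''$ is connected, and is open and closed in the preimage of $\cS$. So $Z$ is a connected component of $\cS$, it is open, and $Z''\to Z$ is a $\Gamma$-torsor. Since the point chosen in \S\ref{constant} was arbitrary, every special affinoid arises in this way.

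To see that $Z$ is an affinoid, choose an open affinoid $R\subset\M^\circ$ containing it. The preimage $R'$ of $R$ in $Q'$ is an affinoid, and it maps into a closed polyannulus in $P'$ which contains $Z'$ as a rational subset. So $Z''$, being open and closed in the preimage of $Z'$, is a rational subset of $R'$. It is then the preimage of a rational subset of $R'/H_1$, for some open normal subgroup $H_1$ of $H'$ contained in $\Gamma$. Thus $Z$ is the quotient of an affinoid by a free action of the finite group $\Gamma/H_1$. This is the adic spectrum of the ring of invariants, which is perfect.

By Lemma~\ref{quotient}, $\ol Z=\ol{Z''}/\Gamma$. By Lemma~\ref{commutator}, $\Gamma$ acts on $\ol{Z''}$ through a finite group of automorphisms $\ol\Gamma$. Suppose $\gamma\in\Gamma$ has a fixed point on $\ol{Z''}$. Then it is trivial on $X$ by Lemma~\ref{free}. So it is a deck transformation of a connected \'etale cover, and having a fixed point it is trivial. Thus $\ol\Gamma$ acts freely, and the kernel of $\Gamma\to\ol\Gamma$ is pro-$p$. Finally, the substitutions in Lemma~\ref{free} are automorphisms of the variety $\A^a\times\Gm^{n-1-a}$ of which $X$ is the perfection. Hence $\ol{Z''}$, with its action of $\ol\Gamma$, is the perfection of an \'etale cover of that variety. This proves part (1) of Thm.~\ref{main}.

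\subsection{Specialization is an isomorphism on $\psi$-parts}

\begin{prop}\label{spiso}
The map $R\Gamma_c(\ol Z,\FF)^\psi\to R\Gamma_c(Z,\FF)^\psi$ is an isomorphism. For every $\Lambda$, the complex $R\Gamma_c(\ol Z,\Lambda)^\psi$ is concentrated in degree $n-1$.
\end{prop}

\begin{proof}
The group $U_1$ stabilizes $Z$, so it is enough to prove both claims for the $\psi$-parts with respect to $U_1$. Because $\LL$ has good reduction on $Z'$, the character $\psi$ is trivial on $I$, and the sheaf on $X$ which it defines is $\ol\LL$. So the $\psi$-part of the specialization map for $Z''$ is
\[ R\Gamma_c(X,\ol\LL)\to R\Gamma_c(Z',\LL). \]
This is an isomorphism by \S\ref{specialization}. Now take derived invariants under $\Gamma$, which commutes with $U_1$. On the right we get the $\psi$-part of $R\Gamma_c(Z,\FF)$. On the left we get that of $R\Gamma_c(\ol Z,\FF)$, since $\ol\Gamma$ acts freely and the kernel of $\Gamma\to\ol\Gamma$ is pro-$p$.

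With $\Lambda_0$-coefficients each $R\Gamma_c(X_m,\ol\LL_{m-1})$ is a free module in degree 1, as one checks modulo $\ell$. So for any $\Lambda$ the K\"unneth formula gives
\begin{equation}\label{kunneth}
R\Gamma_c(\ol{Z''},\Lambda)^\psi=\Big(\bigotimes_{m=2}^nH^1_c(X_m,\ol\LL_{m-1})\Big)[1-n].
\end{equation}
Since $\ol\Gamma$ acts freely, $R\Gamma_c(\ol Z,\Lambda)$ is both the derived invariants and the derived coinvariants of $R\Gamma_c(\ol{Z''},\Lambda)$. Its $\psi$-part therefore lies both in degrees $\geq n-1$ and in degrees $\leq n-1$.
\end{proof}

\subsection{The complement of $\cS$ has no $\psi$-part}

For large $N$ let $P_N\subset P$ be the intersection of the preimages of the $A_m$ of \S\ref{locus}. The $P_N$ are quasi-compact, open and $J$-stable, and they exhaust $P$.

\begin{lemma}\label{vanishing}
$R\Gamma_c(P_N\setminus S,\LL)=0$.
\end{lemma}

\begin{proof}
Write a point of $P$ as $(y_1,\dots,y_n)$. Stratify $P_N\setminus S$ by the largest $m$ for which $(y_m,y_{m+1})\notin S_m$. The $m$th stratum is defined by requiring $(y_i,y_{i+1})$ to lie in $A_i$ for $i<m$, in $A_m\setminus S_m$ for $i=m$, and in $A_i\cap S_i$ for $i>m$. Push forward along the variables $y_{m+2},\dots,y_n$. By base change and the projection formula (\cite{Sch}, \S22), the conditions and the factors $\LL_i$ with $i>m$ are replaced by the pullback of a bounded complex $\F$ on $Y_{m+1}$. Pushing forward along $y_{m+1}$ then gives zero, by Prop.~\ref{onestep}.
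\end{proof}

We can now prove part (2) of Thm.~\ref{main}. By Lemma~\ref{compact} there is a $J$-stable open $Q_0\subset Q$ which is a torsor over $P_N$ under a compact open $U_0\subset U$. Let $\M_0=Q_0/H$, a quasi-compact open subset of $\M^\circ$. Its translates under $U/U_0$ are disjoint; let $\M_N$ be their union. Since the $\abs{u_m}$ are constant on $Z'$, each special affinoid is either disjoint from $\M_N$ or contained in one of these translates. Taking $\psi$-parts with respect to $U_0$, we have
\[ R\Gamma_c(\M_0\setminus\cS,\FF)^\psi=R\Gamma\left(H,R\Gamma_c(P_N\setminus S,\LL)\right)=0. \]
Together with Prop.~\ref{spiso}, this shows that
\begin{equation}\label{finitelevel}
\Big(\bigoplus_{Z\subset\M_0}R\Gamma_c(\ol Z,\Lambda)\Big)^\psi\to R\Gamma_c(\M_0,\Lambda)^\psi
\end{equation}
is an isomorphism when $\Lambda=\FF$.

The map \eqref{finitelevel} is defined for every $\Lambda$. Indeed, a small open $D'\subset\SL_1(D)$ acts trivially on $\ol Z$ by Lemma~\ref{commutator}. So with $\Z/\ell^r$-coefficients $\spe$ lands in $R\Gamma_c(Z/D',\Z/\ell^r)$, and we may pass to the limit. Now let $\Lambda=\Lambda_0$, and take invariants under any open pro-$p$ subgroup of $\SL_1(D)$. The right side becomes a perfect complex, and the left side a direct sum of perfect complexes. The map is an isomorphism modulo $\ell$. By Nakayama's lemma almost all the summands vanish, and the map is an isomorphism. Thus \eqref{finitelevel} is an isomorphism for $\Lambda_0$, and by base change for every $\Lambda$.

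Finally, $H^i_c(\M_N,\Lambda)$ is compactly induced from $H^i_c(\M_0,\Lambda)$, so its $(U,\psi)$-coinvariants are $H^i_c(\M_0,\Lambda)^\psi$. Letting $N\to\infty$ gives the isomorphism of the theorem. It is equivariant because specialization is functorial, and the vanishing statement is part of Prop.~\ref{spiso}. \qed

\subsection{Supercuspidal representations}

In this subsection the coefficients are $\Ql$. Write $H^\circ=H^{n-1}_c(\M^\circ,\Ql)$. The middle cohomology $H_{\mathrm{LT}}$ of the whole Lubin-Tate tower is the compact induction of $H^\circ$ from $G^\circ$ to $G$. Let $\pi$ be an irreducible supercuspidal representation of $\GL_n(K)$, and put
\[ \rho=\JL(\pi),\qquad\varphi=\rec(\pi)\left(\tfrac{n-1}2\right),\qquad\Pi=\pi\boxtimes\rho^\vee\boxtimes\varphi^\vee. \]
Non-abelian Lubin-Tate theory states that $\Pi$ is both the largest $\pi$-isotypic quotient and the largest $\rho^\vee$-isotypic quotient of $H_{\mathrm{LT}}$ (\cite{Boy}, \cite{HT}, \cite{Boy2}; see \cite{Dat}, \S4.1, and \cite{Mie} for the normalization). This is the only result of global origin that we use. By Frobenius reciprocity the quotient map corresponds to a $G^\circ$-equivariant map $\pr_\pi\from H^\circ\to\Pi$, whose image generates $\Pi$ under $D^\times$.

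For a special affinoid $Z$, let $\mathcal J_Z$ be its stabilizer in $G^\circ$. Let $\mathcal K_Z$ be the stabilizer of its $U$-orbit in $(D^\times\times W_K)^\circ$, which acts on $H^{n-1}_c(\ol Z)^\psi$.

\begin{Theorem}\label{cusp}
\begin{enumerate}
\item For every supercuspidal $\pi$ there is a special affinoid $Z$ such that the $\mathcal J_Z$-equivariant map $\pr_\pi\circ\spe\from H^{n-1}_c(\ol Z)\to\Pi$ is nonzero.
\item Let $\tau$ be an irreducible representation of $W_K$. If $\tau\not\cong\varphi$, then
\[ \Hom_{\mathcal K_Z}\left(H^{n-1}_c(\ol Z)^\psi,\rho^\vee\boxtimes\tau^\vee\right) \]
vanishes for all $Z$. If $\tau\cong\varphi$, it is one-dimensional for $Z$ in a single orbit of $U\times(D^\times\times W_K)^\circ$, and zero for all other $Z$.
\item The quotient of $H^\circ$ by the span of the $G^\circ$-translates of the images of the $H^{n-1}_c(\ol Z)$ has no supercuspidal $\SL_n(K)$-subquotient.
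\end{enumerate}
\end{Theorem}

\begin{proof}
By the theorem of Gelfand and Kazhdan, $\pi_{U,\psi}$ is one-dimensional. Since $D^\times$ commutes with $U$, it follows that $\pr_\pi$ is nonzero on $(U,\psi)$-coinvariants. Part (1) now follows from Thm.~\ref{main}.

The largest $\rho^\vee$-isotypic quotient of $(H_{\mathrm{LT}})_{U,\psi}$ is $\Pi_{U,\psi}=\rho^\vee\boxtimes\varphi^\vee$. By Frobenius reciprocity, $\Hom_{(D^\times\times W_K)^\circ}(H^\circ_{U,\psi},\rho^\vee\boxtimes\tau^\vee)$ has dimension 1 if $\tau\cong\varphi$ and 0 otherwise. By Thm.~\ref{main} this space is the product, over the orbits, of the spaces in part (2).

The quotient in part (3) has no $(U,\psi)$-coinvariants. All generic characters of $U$ are conjugate under $G^\circ$, so the same is true for each of them. But every supercuspidal representation of $\SL_n(K)$ is generic with respect to some such character.
\end{proof}

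\section{The curves in positive characteristic}\label{explicit}

By \eqref{kunneth}, $H^{n-1}_c(\ol Z,\Ql)^\psi$ is a direct summand of a tensor product of $n-1$ groups $H^1_c(X_m,\ol\LL_{m-1})$. Assume now that $K$ has characteristic $p$. Then $\psi$ has order $p$, so each factor comes from an Artin-Schreier curve $y^p-y=f(z)$. We normalize $f$ by requiring all of its exponents to be prime to $p$, which determines it uniquely. The shape of $f$ is forced by the additivity of $\sigma\mapsto\LL_\sigma$.

\subsection{A lemma on differences}

For a normalized polynomial $f$ and $c\in k$, let $\delta_cf$ be the normalized polynomial with the same Artin-Schreier class as $f(z+c)-f(z)$. It has smaller degree than $f$, and its coefficients are polynomials in $p$-power roots of $c$.

\begin{lemma}\label{differences}
If $\{\delta_cf:c\in k\}$ is a group under addition, then every exponent in $f$ is $1$ or of the form $1+p^j$.
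\end{lemma}

\begin{proof}
Let $g$ be normalized of degree $d>1$, and write $d-1=ip^j$ with $p\nmid i$. The coefficient of $z^i$ in $\delta_cg$ is a nonzero function of $c$. Indeed the term $z^{d-1}$ contributes a nonzero multiple of $c^{1/p^j}$, while the terms $z^{ip^r}$ with $r<j$ contribute polynomials in $c^{1/p^{j-1}}$.

Let $g$ be an element of our group of maximal degree $e$, and suppose $e>1$. Only finitely many elements of the group have degree $<e$. The group is stable under $\delta_c$, because $\delta_c\delta_{c'}=\delta_{c+c'}-\delta_c-\delta_{c'}$. So $\delta_cg$ takes only finitely many values as $c$ varies, and hence is identically zero. This contradicts the first paragraph. Thus every $\delta_cf$ has degree $\leq1$. This remains true after we delete from $f$ the monomials of degrees $1$ and $1+p^j$. If anything were left, the first paragraph would apply to it with $i>1$, which is impossible.
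\end{proof}

\subsection{The equations}

\begin{Theorem}
Suppose $K$ has characteristic $p$. On the critical circle of $\DD_E$ the reduction of $\LL_s$ is given by $f=cz^{-N}$, with $c\in k^\times$ and $N\geq1$ prime to $p$. On a critical disc it is given by $f=zR(z)+cz$, with $R$ an additive polynomial.
\end{Theorem}

\begin{proof}
We use the notation of \S\ref{sheaves}. We may assume that the group law on sections of $\E_m$ is ordinary addition in $L$. Write the critical radius as $\abs s^\kappa$. By base change, $\LL_\sigma$ is trivial on the region $\abs u>\abs\sigma^\kappa$.

Consider the critical circle, with coordinate $z=u/b$. If $\abs\sigma<\abs s$, then $\LL_\sigma$ is trivial on it. If $\abs\sigma=\abs s$ and $\sigma=\iota(s)$, then $\LL_\sigma$ has reduction $f(z/\beta)$, where $\beta$ is the reduction of $\iota(b)/b$. Taking $b$ to be a rational power of $s$, we see that every $\beta\in k^\times$ occurs. So the $f(z/\beta)$, together with 0, form a group. We saw in the proof of Prop.~\ref{stationary} that $f$ is a polynomial in $z^{-1}$. If it involved both $z^{-i}$ and $z^{-j}$, with $i<j$, then considering $f(z)+f(z/\beta)$ would give $(1+\beta^i)^j=(1+\beta^j)^i$ for all $\beta$. The coefficients of $\beta^i$ on the two sides are $j\neq0$ and $0$. So $f$ is a monomial.

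Now let $\Delta=\{\abs{u-a}\leq\abs b\}$ be a critical disc. The disc and the good reduction of $\LL_s$ on it are defined over a finite extension $k\ls{w^{1/p^\infty}}$ of $F_m$. After perturbing $a$ and $b$ and replacing $w$ by a root, we may assume that $a,b\in wk[w]$. Also $s=s(w)$ is a fractional power series. For $w'\in L$ with $0<\abs{w'}<1$, base change along $w\mapsto w'$ shows that $\LL_{s(w')}$ has reduction $f$ on the disc with coordinate $(u-a(w'))/b(w')$.

Let $\Delta^\vee$ be the connected component containing $w$ of the set of $w'$ with $\abs{a(w')-a(w)}\leq\abs{b(w)}$. This is a closed disc which avoids 0. On it $b(w')/b(w)$ reduces to 1, while the reduction $c$ of $(a(w)-a(w'))/b(w)$ takes every value in $k$. For $w'\in\Delta^\vee$, therefore, the sheaf $\LL_{s(w')-s(w)}$ has good reduction $\delta_cf$ on $\Delta$.

On $\Delta^\vee$ the function $s$ is a uniform limit of polynomials in $p$-power roots of $w'$, and these map closed discs onto closed discs. So the differences $s(w')-s(w)$ are dense in a closed disc around 0, which is a group. Moreover $\LL_\sigma$ is trivial on $\Delta$ for all small $\sigma$. It follows that $\{\delta_cf\}$ is the image of this group under a homomorphism, and Lemma~\ref{differences} applies.
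\end{proof}

The curves $y^p-y=zR(z)$ are those of van der Geer and van der Vlugt \cite{GV}. Thus in positive characteristic the Whittaker part of the cohomology of the Lubin-Tate tower, at every height and every depth, is assembled from just two families of curves.

\end{document}
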